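# Sharpness of level-set percolation for Ginzburg–Landau interfaces and the membrane model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that level-set percolation for the uniformly convex Ginzburg–Landau ($\nabla\phi$) model on $\mathbb Z^d$, $d\ge3$, has a sharp phase transition. Connection probabilities decay stretched-exponentially at every subcritical level, and local uniqueness holds at every supercritical level. This proves a conjecture of Rodriguez for the nearest-neighbour model. The same argument gives supercritical sharpness for the membrane model in $d\ge5$. The main step is a transfer of pivotality, of unbounded range, carried out in the noise that drives the field.

## 1. Introduction

Throughout, $d\ge3$, and distances and diameters refer to the sup norm $|\cdot|$. We write $B_r(x)=\{y:|y-x|\le r\}$, $\partial B_r(x)=\{y:|y-x|=r\}$ and $B_r=B_r(0)$. Paths and clusters are nearest-neighbour. A $*$-path has steps of sup norm at most one.

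Let $V\in C^2(\mathbb R)$ be even, with $0<c_-\le V''\le c_+$. For finite $\Lambda\subset\mathbb Z^d$, let $\mu_\Lambda$ be the probability measure on $\mathbb R^\Lambda$ with density proportional to $e^{-H_\Lambda}$, where
$$H_\Lambda(\phi)=\sum_{\text{edges }\{x,y\}\text{ meeting }\Lambda}V(\phi_x-\phi_y),\qquad \phi=0\text{ outside }\Lambda .$$
The *Ginzburg–Landau field* is the weak limit of $\mu_\Lambda$ as $\Lambda\uparrow\mathbb Z^d$. Section 3 includes a proof that this limit exists. For quadratic $V$ it is the Gaussian free field (GFF).

For $d\ge5$, the *membrane model* is the centred Gaussian field with covariance $g*g$, where $g$ is the Green function of simple random walk.

Let $h_*$ be the infimum of the levels $h$ at which $\{\phi\ge h\}$ almost surely has no infinite cluster.

**Theorem 1.** *Let $\phi$ be a Ginzburg–Landau field in $d\ge3$, or the membrane model in $d\ge5$. Then $h_*$ is finite, and there is $b>0$ such that the following hold for each $h\neq h_*$ and all large $R$.*

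1. *If $h>h_*$, then $\{\phi\ge h\}$ connects $0$ to $\partial B_R$ with probability at most $e^{-R^b}$.*
2. *If $h<h_*$, then with probability at least $1-e^{-R^b}$ the set $\{\phi\ge h\}\cap B_R$ has exactly one cluster of diameter at least $\sqrt R$, and this cluster has diameter at least $R$.*

In the usual notation, this gives the equality of critical parameters $\bar h=h_*=h_{**}$.

### Previous results and what is new

- For the GFF, Duminil-Copin, Goswami, Rodriguez and Severo [DGRS] proved $\bar h=h_*=h_{**}$. Their proof uses a decomposition into independent finite-range Gaussian fields.
- For general $V$, Rodriguez [Ro] proved stretched-exponential decay above a finite level $h_+$. Assuming translation invariance, he obtained a well-behaved infinite cluster below a finite level $h_-$. He conjectured that both levels equal $h_*$. To my knowledge, neither equality was known for any non-quadratic $V$.
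- For the membrane model, Chiarini and Nitzschner [CN] showed that the three critical parameters are finite and asked whether they coincide. Muirhead [Mu] proved subcritical sharpness for it, and for a wide class of Gaussian fields with a finite-range decomposition. He listed as open both supercritical sharpness beyond the GFF and sharpness for strongly correlated models without such a decomposition.
- Severo [Se] treated both phases for a class of smooth Gaussian fields with integrable correlations. Among strongly correlated Gaussian fields in $d\ge3$, Chiarini, Muirhead and Nitzschner [CMN, after (1.12)] record the GFF as the only case settled as of December 2026.

Both parts of Theorem 1 are thus new for Ginzburg–Landau fields, and part 2 is new for the membrane model. They follow from a general result, Theorem 2 below. We do not treat the many-body and non-convex potentials that also appear in [Ro].

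Theorem 1 also verifies the sharpness hypothesis of [CMN, Theorem 1.6] for the membrane model. Normalise the covariance to be asymptotic to $\|x\|_2^{4-d}$, and let $D^1\subset\operatorname{int}D^2$ be smooth compact domains with $D^2$ simply connected. That theorem now gives, for every $h<h_*$,
$$-\log \mathbb P\big[\{\phi\ge h\}\text{ does not connect }RD^1\text{ to }(RD^2)^c\big]\sim\tfrac12(h_*-h)^2\,\mathrm{Cap}_{d-4}(\partial D^1)\,R^{d-4},$$
where $\mathrm{Cap}_{d-4}$ is the Riesz capacity.

### Method

The guiding idea comes from the work of Hartarsky and Silva [HS] on constrained-degree percolation. They work with the independent variables that drive a dynamics. In the spirit of [AG], they convert a pivotality of unbounded range into the pivotality that appears in Russo's formula. The conversion is affordable because the tail of the range of dependence decays faster than the cost grows.

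We do this for the Langevin dynamics. Here the tail at range $L$ is only $e^{-L^a}$, so an explicit surgery of exponential cost is too expensive. Lemmas 5 and 6 replace it by a transfer of polynomial cost, using Harris' inequality and the Gaussian $L^1$ Poincaré inequality.

The overall architecture follows [DGRS]: an auxiliary level $\tilde h$, and an interpolation in a hypothetical intermediate phase. The transfer replaces their bridging constructions and needs no independence between scales.

## 2. A general theorem

Let $(W_x)_{x\in\mathbb Z^d}$ be independent two-sided Brownian motions. Divide $[-2^m,0]$ into intervals of length $2^{-m}$, and let $\xi^m_x$ be the standard Gaussian vector of normalised increments of $W_x$ over these intervals.

A field $X$ is **$L$-local** if, for some $m$,
$$X_x=F_x\big((\xi^m_{x+y})_{y\in B_L}\big),$$
where each $F_x$ is nondecreasing in every coordinate and has Euclidean Lipschitz constant at most $L^2$. Since $\xi^m$ is a nondecreasing $1$-Lipschitz function of $\xi^{m+1}$, finitely many local fields can be written with a common $m$. We drop $m$ and call $\xi$ the *noise*.

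The field is **homogeneous** if $F_x$ does not depend on $x$ and is invariant under permutations and sign changes of the coordinates of $y$.

A field $\phi$ is **admissible** if there are $a\in(0,1]$ and, for all large $L$, homogeneous $L$-local fields $\phi^L$ such that
$$\sup_x\mathbb P\big[|\phi_x-\phi^L_x|>L^{-a}\big]\le e^{-L^a}.\tag{1}$$
An admissible field is invariant in law under all lattice symmetries. It is also positively associated, by Harris' inequality and the stability of association under convergence in law [EPW].

We say that $\phi$ has **finite energy** if for every finite $Q$ and every $M$ there is $c>0$ with the following property. On the event that $|\phi_y|\le M$ for all $y\notin Q$ within distance $2$ of $Q$, the conditional law of $\phi|_Q$ given $\phi|_{Q^c}$ has a density lying in $[c,1/c]$ on $[-M,M]^Q$.

**Theorem 2.** *Let $\phi$ be admissible. Then $h_*$ is finite, and there is $b>0$ such that the following hold.*

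1. *Part 1 of Theorem 1 holds.*
2. *Let $h<h'<h_*$ and let $R$ be large. With probability at least $1-e^{-R^b}$, the set $\{\phi\ge h\}\cap B_R$ has a cluster of diameter at least $R$, and all clusters of $\{\phi\ge h'\}\cap B_R$ of diameter at least $\sqrt R$ are connected to each other in $\{\phi\ge h\}\cap B_{2R}$.*
3. *If $\phi$ has finite energy, part 2 of Theorem 1 holds.*

For example, let $\phi_x=\sum_yq(y)\xi^0_{x+y}$, where $q\ge0$ is lattice-symmetric and $\sum_{|y|>L}q(y)^2\le CL^{-\alpha}$ for some $\alpha>0$. Truncating $q$ shows that $\phi$ is admissible with any $a<\min(1,\alpha/3)$. The membrane model is the case $q=g$. It has finite energy by its domain Markov property, which has range two [CN, Section 2]. Section 3 verifies the hypotheses for Ginzburg–Landau fields, so Theorem 2 implies Theorem 1.

A configuration is a subset $\omega\subset\mathbb Z^d$. Let $\mathsf C(r,R)$ be the event that $\omega$ contains a path from $B_r$ to $\partial B_R$. Write $P^X_h[A]=\mathbb P[\{X\ge h\}\in A]$ and $P_h=P^\phi_h$. Constants $c,C$ may depend on the field and on fixed parameters, but not on scales tending to infinity.

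## 3. Ginzburg–Landau fields are admissible

As in [FS], we couple Langevin dynamics by driving them with the same noise:
$$d\Phi_t=-\nabla H_\Lambda(\Phi_t)\,dt+\sqrt2\,dW_t .$$
This equation can be solved pathwise for any continuous driver. If two drivers differ by an absolutely continuous function $w$, the difference $u$ of the solutions satisfies, in $\Lambda$,
$$\dot u=\mathcal L_tu+\sqrt2\,\dot w,\qquad \mathcal L_tu(x)=\sum_{y\sim x}\kappa_t(x,y)\big(u(y)-u(x)\big).\tag{2}$$
The conductances $\kappa_t(x,y)=\kappa_t(y,x)\in[c_-,c_+]$ are averages of $V''$. The Dirichlet Poincaré inequality gives
$$\tfrac d{dt}\|u\|_{\ell^2}^2\le-2\lambda_\Lambda\|u\|_{\ell^2}^2+2\sqrt2\,\|u\|_{\ell^2}\|\dot w\|_{\ell^2}\le\lambda_\Lambda^{-1}\|\dot w\|_{\ell^2}^2,\tag{3}$$
where $\lambda_\Lambda>0$ and $\lambda_{B_L}\ge cL^{-2}$.

For $w=0$, the first inequality is an exponential contraction. Hence the solution started from $0$ at time $-\tau$ converges in probability, as $\tau\to\infty$, to a stationary solution $\Phi^\Lambda_t$ with marginal $\mu_\Lambda$. Below, $\|\cdot\|_p$ denotes the norm in $L^p(\mathbb P)$.

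**Lemma 3.** *For large $L$, all $p\ge\log L$ and all finite $\Lambda,\Lambda'\supset B_L$,*
$$\|\Phi^\Lambda_0(0)-\Phi^{\Lambda'}_0(0)\|_p\le C\sqrt{p\log L}\;L^{-1/6}.$$

*Proof.* Put $u_t=\Phi^\Lambda_{-t}-\Phi^{\Lambda'}_{-t}$. As in (2), $\dot u_t=-\mathcal L_{-t}u_t$ on $B_L$. Let $r=\lceil L^{1/3}\rceil$, and write $\bar f(y)$ for the average of $f$ over $B_r(y)$.

The measure $\mu_\Lambda$ is centred. By the Brascamp–Lieb inequality [BL, Theorem 5.1], the absolute moments of a linear functional under $\mu_\Lambda$ are at most those for the potential $c_-t^2/2$. Since $g(x)\le C(1+|x|)^{2-d}$, this gives $\|u_t(y)\|_p\le C\sqrt p$ and $\|\bar u_t(y)\|_p\le C\sqrt{p/r}$.

Let $M_t$ and $\bar M_t$ be the maxima of $|u_t|$ and $|\bar u_t|$ over $B_{2L}$. Since $|B_{2L}|^{1/p}\le C$,
$$\|M_t\|_p\le C\sqrt p,\qquad\|\bar M_t\|_p\le C\sqrt{p/r}.\tag{4}$$

Given the conductances, let $q_t$ be the law at time $t$ of the walk started at $0$ that jumps along the edges of $B_L$ at rates $\kappa_{-t}$. Extend $q_t$ by zero. The jump rates are bounded, so a Poisson tail bound gives $q_t(\partial B_L)\le e^{-L}$ for $t\le\tau:=cL$, if $c$ is small. By symmetry of the conductances, only edges leaving $B_L$ contribute to the derivative of $\langle q_t,u_t\rangle$. Thus
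$$\big|\tfrac d{dt}\langle q_t,u_t\rangle\big|\le Ce^{-L}M_t\qquad(t\le\tau).$$

We now use entropy, as in Nash's method. With sums over the edges of $B_L$,
$$\frac d{dt}\Big(-\sum_xq_t(x)\log q_t(x)\Big)\ge c_-\sum_{\{x,y\}}\frac{(q_t(x)-q_t(y))^2}{q_t(x)+q_t(y)}\ge\frac{c_-}{2d}\Big(\sum_{\{x,y\}}|q_t(x)-q_t(y)|\Big)^2 .$$
The entropy lies in $[0,\log|B_L|]$. Let $D_t$ be the sum of $|q_t(x)-q_t(y)|$ over all edges of $\mathbb Z^d$. Edges leaving $B_L$ contribute at most $de^{-L}$, so $\int_0^\tau D_t^2\,dt\le C\log L$ deterministically.

Since $\|q_t-\bar q_t\|_{\ell^1}\le CrD_t$,
$$|\langle q_t,u_t\rangle|\le|\langle q_t,\bar u_t\rangle|+|\langle q_t-\bar q_t,u_t\rangle|\le\bar M_t+CrD_tM_t .$$
We have $u_0(0)=\langle q_0,u_0\rangle$. Averaging over $t\in[0,\tau]$ and applying Cauchy–Schwarz gives
$$|u_0(0)|\le\frac1\tau\int_0^\tau\bar M_t\,dt+Cr\sqrt{\frac{\log L}L}\,\Big(\frac1\tau\int_0^\tau M_t^2\,dt\Big)^{1/2}.$$
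Minkowski's inequality and (4) finish the proof. ∎

By Lemma 3 and its translates, $\Phi_0^\Lambda(x)$ converges in mean square to a limit $\phi_x$ as $\Lambda\uparrow\mathbb Z^d$. This limit is the Ginzburg–Landau field. It satisfies the DLR equations, so it has finite energy.

Take $a=1/10$ and $p=L^a$. The bound of Lemma 3 is then $o(L^{-a})$. By Fatou's lemma and Markov's inequality, for large $L$,
$$\mathbb P\big[|\phi_x-\Phi_0^{B_L(x)}(x)|>\tfrac12L^{-a}\big]\le\tfrac12e^{-L^a}.$$

To define $\phi^L_x$, run the dynamics in $B_L(x)$ from $0$ at time $-2^k$, driven by the piecewise linear interpolation of $W$ with mesh $2^{-m}$, where $m\ge k$. Take the value at site $x$ and time $0$.

This is a nondecreasing function of $\xi^m$, by the maximum principle for (2). By (3), its Lipschitz constant is at most $CL\le L^2$. It converges in probability to $\Phi_0^{B_L(x)}(x)$ as $m\to\infty$ and then $k\to\infty$. Suitable choices of $k$ and $m$ give a homogeneous $L$-local field satisfying (1).

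From now on, $\phi$ is any admissible field.

## 4. Two auxiliary levels

We begin with a renormalisation lemma of a standard type; compare [RS].

**Lemma 4.** *There are $\eta_0,b_0>0$, and for each $\varepsilon>0$ a number $\rho_0$, with the following property. Let $\rho\ge\rho_0$ be an integer. Let $G$ be a set of functions $\psi$ defined by a finite Boolean combination of inequalities on the individual values $\psi_x$, $x\in B_{8\rho}$. Suppose that*
$$\mathbb P\big[\text{every }\psi\text{ with }|\psi-\phi|\le\varepsilon\text{ on }B_{8\rho}\text{ belongs to }G\big]\ge1-\eta_0 .$$
*Call $v\in\mathbb Z^d$ good if $\phi_{\rho v+\cdot}\in G$, and bad otherwise. Then, for large $s$, a $*$-path of bad sites joins $0$ to $\partial B_s$ with probability at most $e^{-s^{b_0}}$.*

*Proof.* Call $v$ *$t$-bad* for a field if some perturbation of sup norm at most $t$ makes it bad. Fix an integer $\lambda\ge30$ with $\lambda^a\ge2$, and put $t_k=2^{-k}\varepsilon$. Let $p_k$ be the probability of a $*$-path from $B_{\lambda^k}$ to $\partial B_{2\lambda^k}$ that is $t_k$-bad for $\phi$. Then $p_0\le3^d\eta_0$.

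A crossing at scale $k+1$ contains crossings of two translated annuli of scale $k$, whose centres lie in $\lambda^k\mathbb Z^d$ and are at least $(\lambda-2)\lambda^k$ apart. There are at most $C_1=C_1(\lambda,d)$ choices for this pair.

Let $L=\rho\lambda^k$. Each of the two crossing events depends on the field in a box of radius $10L$, and for $\phi^L$ they are independent. For large $\rho$ we have $L^{-a}\le t_k/4$ for all $k$. Replacing $\phi$ by $\phi^L$, and then back, gives
$$p_{k+1}\le C_1\big((p_k+e_k)^2+e_k\big),\qquad e_k=2|B_{10L}|e^{-L^a}.$$

Set $c_0=1/(5C_1)$. For large $\rho$ we have $e_k\le c_0^2e^{-2^{k+1}}$ for all $k$. If $3^d\eta_0\le c_0/e$, induction gives $p_k\le c_0e^{-2^k}$, which proves the lemma. ∎

Let $K=7d^3$, and define
$$h_{**}=\inf\Big\{h:\liminf_{R\to\infty}P_h[\mathsf C(R,2R)]=0\Big\},\qquad \tilde h=\sup\Big\{h:\liminf_{r\to\infty}r^{2dK}P_h[\mathsf C(r,r^K)^c]=0\Big\},$$
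with $\sup\emptyset=-\infty$.

The level $h_{**}$ is finite. To see this, apply Lemma 4 to $G=\{|\psi|<M\text{ on }B_{8\rho}\}$ with $M$ large. With probability tending to one, $\{|\phi|\ge M\}\cap B_{2R}$ has no $*$-path of diameter at least $R$. This gives $h_{**}\le M$ directly, and $h_{**}\ge-M$ by duality in a coordinate plane.

For $h>h_{**}$, apply Lemma 4 to $G=\{\psi:\{\psi\ge h\}\notin\mathsf C(\rho,2\rho)\}$, with $\varepsilon<h-h_{**}$ and a suitable $\rho$. The map $x\mapsto\lfloor x/\rho\rfloor$ sends a long path in $\{\phi\ge h\}$ to a bad $*$-path. Hence, for any $b<b_0$,
$$P_h[\mathsf C(0,R)]\le e^{-R^b}\qquad(h>h_{**},\ R\text{ large}).\tag{5}$$
In particular, $h_*\le h_{**}$ and $\tilde h\le h_{**}$.

For $h<h_{**}$, a union bound over $\partial B_n$ gives
$$P_h[\mathsf C(0,n)]\ge cn^{-(d-1)}\qquad(n\ge1).\tag{6}$$
We now use a reflection argument, as in [Ce]. By (6) and symmetry, some $z$ with $z_1=n$ is connected to $0$ in $B_n$ with probability at least $cn^{-2(d-1)}$. By reflection and association, $0$ is connected to $2ne_1$ in $B_n\cup B_n(2ne_1)$ with probability at least $cn^{-4(d-1)}$. Change one coordinate at a time, using one extra site to correct each parity. This gives, for large $L$,
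$$P_h[u\leftrightarrow v\text{ in }B_{4L}]\ge cL^{-4d(d-1)}\ge2L^{-4d^2}\qquad(h<h_{**},\ u,v\in B_{2L}).\tag{7}$$

## 5. Transfer of pivotality

In this section $X$ is $L$-local, but not necessarily homogeneous. Let $A$ be a nontrivial increasing event depending on a finite set of sites. Its *threshold* is
$$T=\max_{\omega\in A}\,\min_{x\in\omega}X_x,$$
where $\omega$ ranges over subsets of that finite set. Thus $\{X\ge h\}\in A$ exactly when $T\ge h$.

For finite $D\subset\mathbb Z^d$, define the influence of the noise in $D$ by
$$I_D(h)=\mathbb E[p(1-p)],\qquad p=\mathbb P\big[T\ge h\,\big|\,\xi|_{D^c}\big].$$
The next lemma plays the role of Russo's formula. Related Gaussian inequalities appear in [DM, Mu].

**Lemma 5.** *For all $r\ge0$ and all measurable $w\ge0$,*
$$\int w(h)\sum_xI_{B_r(x)}(h)\,dh\le L^2\,|B_{r+L}|\;\mathbb E[w(T)].$$

*Proof.* This is an inequality between measures, so we may take $w$ continuous with compact support. Let $\chi$ be a primitive of $w$, and let $T'$ be the threshold after resampling the noise in $D$.

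Pisier's inequality [Pi] states that $\mathbb E|f(\xi)-f(\xi')|\le\sqrt{\pi/2}\;\mathbb E\|\nabla f(\xi)\|$ for Lipschitz $f$ and independent standard Gaussian vectors $\xi,\xi'$. Applying it conditionally on $\xi|_{D^c}$ gives
$$\int w(h)I_D(h)\,dh=\tfrac12\mathbb E|\chi(T)-\chi(T')|\le\mathbb E\big[w(T)\,\|\nabla_DT\|\big].$$

At every point, $T$ equals one of finitely many $X_z$. The gradients of two Lipschitz functions agree almost everywhere on the set where the functions agree. So, almost surely, $\nabla T$ has norm at most $L^2$ and is supported in some $B_L(z)$. Hence $\sum_x\|\nabla_{B_r(x)}T\|\le L^2|B_{r+L}|$. ∎

Fix a site $x$. For $u,v\in B_{2L}(x)$, let $A^{uv}$ be the set of $\omega$ such that $\omega\cup\gamma\in A$ for *every* path $\gamma\subset B_{4L}(x)$ from $u$ to $v$. Put
$$A_x^+=\bigcup_{u,v\in B_{2L}(x)}A^{uv},\qquad A_x^-=\{\omega:\omega\setminus B_{2L}(x)\in A\}.$$
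These events are increasing, and $A^-_x\subset A\subset A_x^+$.

**Lemma 6 (Transfer).**

(a) *Suppose that*
$$P^X_h[u\leftrightarrow v\text{ in }B_{4L}(x)]\ge L^{-4d^2}\quad\text{for all }u,v\in B_{2L}(x).\tag{8}$$
*Then $P_h^X[A_x^+\setminus A]\le2L^{4d^2}|B_{2L}|^2\,I_{B_{5L}(x)}(h)$.*

(b) *Suppose that $A=\mathsf C(n,N)$, that $2L<R\le(N-n)/2$, and that $P_h^X[B_{2L}(x)\not\leftrightarrow\partial B_R(x)]\ge\delta>0$. Then $P^X_h[A\setminus A_x^-]\le2\delta^{-1}I_{B_{R+L}(x)}(h)$.*

*Proof.* Let $D$ be the box appearing in the conclusion. Write $P'$ for the law of $\{X\ge h\}$ given $\xi|_{D^c}$, and let $p=P'[A]$. Harris' inequality applies to $P'$.

(a) The event $J=\{u\leftrightarrow v\text{ in }B_{4L}(x)\}$ depends only on $\xi|_D$, and $A^{uv}\cap J\subset A$. Thus $p\ge L^{-4d^2}P'[A^{uv}]$. Summing over $u,v$ gives
$$P'[A_x^+\setminus A]\le\min\big(1-p,\;L^{4d^2}|B_{2L}|^2p\big).$$

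(b) The decreasing event $J=\{B_{2L}(x)\not\leftrightarrow\partial B_R(x)\}$ depends only on $\xi|_D$. A path witnessing $A$ has diameter at least $2R$, so on $J$ it avoids $B_{2L}(x)$. Hence $(A_x^-)^c\cap J\subset A^c$, and $1-p\ge\delta P'[(A_x^-)^c]$. Therefore
$$P'[A\setminus A_x^-]\le\min\big(p,\;\delta^{-1}(1-p)\big).$$

In both cases, use $\min(p,1-p)\le2p(1-p)$ and take expectations. ∎

For $A=\mathsf C(n,N)$, define the coarse pivotality event
$$\mathrm{Piv}_x=\{\omega:\ \omega\cup B_{2L}(x)\in A,\ \ \omega\setminus B_{2L}(x)\notin A\}.$$
Take a crossing in $\omega\cup B_{2L}(x)$, and let $u,v$ be its first and last sites in $B_{2L}(x)$. The portion between them can be replaced by any path from $u$ to $v$. Consequently
$$\mathrm{Piv}_x\subset(A_x^+\setminus A)\cup(A\setminus A_x^-).\tag{9}$$

## 6. Comparison with a finite-range field

In this section we suppose that $\tilde h<h_{**}$, and we fix a compact interval $\mathcal J\subset(\tilde h,h_{**})$.

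**Lemma 7.** *Let $L$ be large and even, and let $(Y,Z)$ be either ordering of $(\phi^{L/2},\phi^L)$. For all $h\in\mathcal J$ and all $A=\mathsf C(n,N)$ with $N-n\ge2(2L)^K$,*
$$P^Y_h[A]\le P^Z_{h-9L^{-a}}[A].$$

*Proof.* Put $\varepsilon=3L^{-a}$, $R=(2L)^K$ and $\beta=2e^{-(L/2)^a}$. The event $\mathcal B_x=\{Y_x>Z_x+\varepsilon\}$ depends only on the noise in $B_L(x)$. By (1), its probability is at most $\beta$.

For $\sigma\in\{0,1\}^{\mathbb Z^d}$, set $X_x^\sigma=Y_x$ if $\sigma_x=0$, and $X_x^\sigma=Z_x+\varepsilon$ if $\sigma_x=1$. This is an $L$-local field. Let $T^\sigma$ be its threshold for $A$.

On any given box of radius $R$, we have $|X^\sigma-\phi|\le2\varepsilon$ except with probability $|B_R|\beta$. Apply (7) at a fixed level in $(\max\mathcal J,h_{**})$, and the definition of $\tilde h$ at a fixed level in $(\tilde h,\min\mathcal J)$. For large $L$, both hypotheses of Lemma 6 then hold for $X^\sigma$, with $\delta=R^{-2d-1}$. They hold for all $\sigma$, all $x$ and all levels $t\in[h-2\varepsilon,h]$.

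By (9) and Lemmas 5 and 6, every $w\ge0$ supported in $[h-2\varepsilon,h]$ satisfies
$$\int w(t)\sum_xP_t^{X^\sigma}[\mathrm{Piv}_x]\,dt\le L^{C}\,\mathbb E[w(T^\sigma)],\tag{10}$$
where $C$ depends only on $d$.

Now let $w$ be a continuous probability density supported in $[h-\varepsilon,h]$, with distribution function $\chi$. Let $\sigma$ be i.i.d. Bernoulli($s$), independent of the noise, and set $f(s)=\mathbb E[\chi(T^\sigma+s\varepsilon)]$. Write $T_x^i$ for the threshold when $\sigma_x$ is set to $i$. Only finitely many $\sigma_x$ matter, so
$$f'(s)=\varepsilon\,\mathbb E[w(T^\sigma+s\varepsilon)]+\sum_x\mathbb E\big[\chi(T_x^1+s\varepsilon)-\chi(T_x^0+s\varepsilon)\big].$$

The term indexed by $x$ is at least $-\int w(t+s\varepsilon)\,\mathbb P[T_x^1<t\le T_x^0]\,dt$. On the event $T_x^1<t\le T^0_x$, the event $\mathcal B_x$ occurs and $\{X^\sigma\ge t\}\in\mathrm{Piv}_x$. Given $\sigma$, these two events are independent, because the second depends only on the noise outside $B_L(x)$.

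Applying (10) to $w(\cdot+s\varepsilon)$ and averaging over $\sigma$, we get, for large $L$,
$$f'(s)\ge(\varepsilon-\beta L^C)\,\mathbb E[w(T^\sigma+s\varepsilon)]\ge0.$$
Therefore $P^Y_h[A]\le f(0)\le f(1)\le P^Z_{h-3\varepsilon}[A]$. ∎

Given $\varepsilon>0$, choose a large power of two $\ell$ with $\sum_{k\ge0}10(2^k\ell)^{-a}\le\varepsilon$. Let $N\ge2n$ be large, and let $L$ be the largest power of two with $4(2L)^K\le N$. Apply Lemma 7 at each dyadic scale between $\ell$ and $L$, in both directions. Then compare $\phi^L$ with $\phi$ on $B_N$, using (1) and a union bound. Whenever $[h-\varepsilon,h+\varepsilon]\subset\mathcal J$, we obtain
$$P^{\phi^\ell}_{h+\varepsilon}[\mathsf C(n,N)]-e^{-N^c}\le P_h[\mathsf C(n,N)]\le P^{\phi^\ell}_{h-\varepsilon}[\mathsf C(n,N)]+e^{-N^c}.\tag{11}$$

## 7. There is no intermediate phase

The next result adapts the methods of Duminil-Copin–Raoufi–Tassion [DRT] and Grimmett–Marstrand [GM] to local fields.

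**Proposition 8.** *Let $X$ be homogeneous and $\ell$-local. Suppose that $P^X_h[\mathsf C(0,n)]\ge n^{-d}$ for all large $n$. Then, for every $h'<h$,*
$$P^X_{h'}[B_r\not\leftrightarrow\infty]\le Ce^{-cr}.$$

*Proof.* **Step 1: percolation at every level $h_0<h$.** Put $\theta_n(t)=P_t^X[\mathsf C(0,n)]$ for $n\geq1$, $\theta_0=1$, and $\bar\theta_n=\frac1n\sum_{k<n}\theta_k$.

Choose $k$ uniformly in $\{1,\dots,n\}$ and explore the clusters in $B_n$ that meet $\partial B_k$. To test a site $y$, reveal the noise in $B_\ell(y)$. This algorithm determines $\mathsf C(0,n)$, and it reveals each $\xi_x$ with probability at most $C\bar\theta_n$.

The OSSS inequality [OSSS] bounds the variance of a Boolean function of independent variables by the sum, over the variables, of the revealment probability times the probability that resampling changes the value. Together with Lemma 5, it gives, for almost every $t$,
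$$\theta_n(1-\theta_n)\le C\bar\theta_n\sum_xI_{\{x\}}(t)\le-C\bar\theta_n\theta_n'.$$
Both $\theta_n$ and $\bar\theta_n$ are nonincreasing in $t$, and $\theta_n\le\bar\theta_n$. Hence
$$\bar\theta_n(t)\le\delta\le\tfrac12\quad\Longrightarrow\quad\theta_n(t+s)\le e^{-cs/\delta}\quad\text{for all }s\ge0.\tag{12}$$
Also $\bar\theta_{4n}\le\frac14\bar\theta_n+\theta_n$. So, for all small $\delta$, the bound $\bar\theta_n(t)\le\delta$ implies $\bar\theta_{4n}(t+\sqrt\delta)\le\delta/2$.

Suppose there is no percolation at $h_0$. Choose a small $\delta$ with $h_0+5\sqrt\delta\le h$, and then $n$ with $\bar\theta_n(h_0)\le\delta$. Iteration gives $\bar\theta_{4^kn}(h_0+4\sqrt\delta)\le2^{-k}\delta$. By (12), $\theta_{4^kn}(h)\le e^{-c2^k}$, contradicting the hypothesis.

**Step 2: independent sprinkling.** We may assume $\mathbb P[X_0<h']>0$, since otherwise there is nothing to prove. By monotonicity, there is $M$ such that $X_x\ge h$ when all its noise coordinates are at least $M$, and $X_x<h'$ when they are all at most $-M$.

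Let $\varepsilon=(h-h')/3$ and $t=h-2\varepsilon$. We claim that, for some $\delta>0$ and an independent Bernoulli($\delta$) set of sites $\zeta$, the following stochastic dominations hold:
$$\{X\ge t\}\cup\zeta\preceq\{X\ge t-\varepsilon\},\qquad\{X\ge t\}\setminus\zeta\succeq\{X\ge t+\varepsilon\}.$$

Let each site mark each of the real noise coordinates on which it depends, independently with probability $\delta_1$. Let $\zeta$ consist of the sites that mark all of their coordinates. Replace every marked coordinate $z$ by $\max(z,M)$. The level set of the new field at $t$ contains $\{X\ge t\}\cup\zeta$.

For any $\varepsilon'>0$ and a standard Gaussian $z$, we have $\sup_{y\le M}\mathbb P[z+\varepsilon'\le y]/\mathbb P[z\le y]<1$. So, for small $\delta_1$, the modified coordinates, which are i.i.d., are dominated by the original ones shifted by $\varepsilon'$. For small $\varepsilon'$, this shift raises $X$ by at most $\varepsilon$. This proves the first domination, and the second is symmetric.

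Set $\eta=\{X\ge t\}\setminus\zeta$. It percolates by Step 1. It is lattice-symmetric, ergodic and associated, and its restrictions to sets more than $2\ell$ apart are independent. For finite $S$,
$$\mathbb P[\eta\cap S=\emptyset\mid\eta\setminus S]\ge\delta^{|S|}.\tag{13}$$
The union of $\eta$ with an independent Bernoulli($\delta$) set is dominated by $\{X\ge h'\}$. We show that this union percolates in a slab.

**Step 3: seeds.** Let $\zeta',\zeta''$ be independent Bernoulli($\delta/400$) sets, and let $\ell'=2\ell+1$. Choose $k$ such that any set of at least $k$ sites contains a site $y$ with $B_{\ell'}(y)\subset\zeta'$ with probability at least $9/10$.

Given $m$, call $y$ a *seed* if $B_m(y)\subset\zeta''$. A *facet* of $B_n$ is an image of $\{n\}\times[0,n]^{d-1}$ under a symmetry of $B_n$. We claim that there are $m$ and $n>\max(m,\ell')$ such that, for every facet $\Pi$,
$$\mathbb P[\eta\cap B_n\text{ connects }B_m\text{ to a seed in }\Pi]\ge1-\delta^k/10.\tag{14}$$

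Let $U_n$ be the set of sites of $\partial B_n$ connected to $B_m$ in $\eta\cap B_n$. By (13), for fixed $j$,
$$\delta^{dj}\,\mathbb P[1\le|U_n|\le j]\le\mathbb P[U_n\ne\emptyset,\ U_{n+1}=\emptyset]\xrightarrow[n\to\infty]{}0 .$$
Hence $\liminf_n\mathbb P[U_n\text{ contains a seed}]\ge\mathbb P[B_m\leftrightarrow\infty\text{ in }\eta]$. The right side tends to one as $m\to\infty$. By association and symmetry, the failure probability for a given facet is at most the $(d2^d)$-th root of the probability that $U_n$ has no seed. This proves (14).

Now let $\Gamma\supset B_m(z)$ be a deterministic finite set, and let $\Gamma^+$ be its $\ell'$-neighbourhood. Let $\Sigma$ be the set of $y\in\Gamma^+\cap B_n(z)$ that either are seeds in $z+\Pi$, or have a neighbour connected to such a seed in $(\eta\cap B_n(z))\setminus\Gamma^+$. This set depends only on $\eta\setminus\Gamma^+$ and $\zeta''$.

If $\Sigma\cap\eta=\emptyset$, the translate by $z$ of the event in (14) fails, since the last site in $\Gamma^+$ of a connecting path would lie in $\Sigma\cap\eta$. So (13) gives $\mathbb P[|\Sigma|<k]\le1/10$. Therefore the event
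$$\{B_{\ell'}(y)\subset\zeta'\text{ for some }y\in\Sigma\}\tag{15}$$
has probability at least $4/5$, and it involves $\eta$ only outside $\Gamma^+$. On this event, $(\eta\cup\zeta'\cup\zeta'')\cap B_{3n}(z')$ connects $\Gamma$ to every site of some box $B_m(y')$ with $y'\in z+\Pi$, for any $z'\in B_n(z)$.

**Step 4: exploration.** Identify $\mathbb Z^2$ with a coordinate plane. Give each directed edge $e=(v,v')$ of $\mathbb Z^2$ its own independent copies $\zeta'_e,\zeta''_e$, restricted to $B_{3n}(nv)$. Each site lies in the domain of at most $49\cdot4\cdot2<400$ copies. Their union is therefore dominated by a Bernoulli($\delta$) set.

Initially $\Gamma=B_m$ and only the vertex $0\in\mathbb Z^2$ is *reached*. As long as there is an untested edge $e=(v,v')$ from a reached to an unreached vertex, test the first such edge, as follows. Replace $\Gamma$ by its component in
$$\Gamma\cup\big((\eta\cup\zeta'_e\cup\zeta_e'')\cap B_{3n}(nv)\big).$$
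Declare $v'$ reached if the new $\Gamma$ contains a box $B_m(y')$ with $y'\in B_n(nv')$.

Before the test, $\Gamma\supset B_m(z)$ for some $z\in B_n(nv)$. Choose the facet $\Pi$ in direction $v'-v$ whose other coordinates have signs opposite to those of $z-nv$. Then $z+\Pi\subset B_n(nv')$.

A given history of the exploration is determined by the copies already used and by $\eta$ within distance one of $\Gamma$. It is therefore independent of (15). So each test succeeds with conditional probability at least $4/5$.

The reached set thus dominates the cluster of the origin in Bernoulli($4/5$) bond percolation on $\mathbb Z^2$, and it is infinite with positive probability. Deleting the initial box $B_m$ from an infinite $\Gamma$ leaves an infinite component. It follows that some fixed site lies, with positive probability, in an infinite cluster of
$$\{X\ge h'\}\cap(\mathbb Z^2\times[-3n,3n]^{d-2}).$$
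Translates of this event by multiples of $(6n+2\ell+1)e_3$ are independent. For large $r$, at least $cr$ of the translated sites lie in $B_r$. ∎

**Corollary 9.** $\tilde h=h_{**}$.

*Proof.* Otherwise choose $\mathcal J=[h-3\varepsilon,h+3\varepsilon]\subset(\tilde h,h_{**})$, and let $X=\phi^\ell$ be as in (11). By (6) at level $h+2\varepsilon$ and (11), $P^X_{h+\varepsilon}[\mathsf C(0,n)]\ge n^{-d}$ for large $n$. Proposition 8 and (11) then give
$$P_{h-\varepsilon}[\mathsf C(r,r^K)^c]\le P^X_h[\mathsf C(r,r^K)^c]+e^{-r^c}\le Ce^{-cr}+e^{-r^c}.$$
This contradicts $h-\varepsilon>\tilde h$. ∎

## 8. Local uniqueness

Fix $h_2<h_1<\tilde h$. A *crossing* of an annulus $\{s\le|x|<s'\}$ is a path in it from its innermost to its outermost sphere. Put $Q=[0,\rho)^d\cap\mathbb Z^d$ and $\mathcal A_\rho=\{2\rho\le|x|<3\rho\}$. Consider the following properties of a function $\psi$.

- **(G1)** $\{\psi\ge h_1\}$ contains a path from $Q$ to $\partial B_{6\rho}$.
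- **(G2)** All crossings of $\mathcal A_\rho$ in $\{\psi\ge h_1\}$ lie in one cluster of $\{\psi\ge h_2\}\cap\mathcal A_\rho$.

**Proposition 10.** *There are $\varepsilon>0$ and a sequence $\rho\to\infty$ along which, with probability tending to one, every $\psi$ with $|\psi-\phi|\le\varepsilon$ on $B_{8\rho}$ satisfies (G1) and (G2).*

The proof reduces the number of crossing clusters by sprinkling, an idea of Benjamini and Tassion [BT]. The transfer lemma makes $d$ rounds sufficient.

*Proof.* Choose $\varepsilon>0$ with $h_1+\varepsilon<\tilde h$ and $(d+4)\varepsilon\le h_1-h_2$. There are arbitrarily large $L$ such that, with $R=L^K$,
$$P_{h_1+\varepsilon}[\mathsf C(L,R)^c]\le R^{-2d}.$$
Put $X=\phi^L$, $n=\lfloor R/3^{d+2}\rfloor$, $\rho=3^dn$ and $t_j=h_1-(j+2)\varepsilon$.

Let $\mathcal E$ be the event that $|X-\phi|\le\varepsilon$ on $B_{2R}$ and that, for every $x\in B_R$, the set $\{\phi\ge h_1+\varepsilon\}$ connects $B_L(x)$ to $\partial B_R(x)$. Then $\mathbb P[\mathcal E^c]\le CR^{-d}$. On $\mathcal E$, every $\psi$ as in the statement satisfies (G1). Also, within $B_{8\rho}$,
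$$\{\psi\ge h_1\}\subset\{X\ge t_0\},\qquad\{X\ge t_d\}\subset\{\psi\ge h_2\}.$$

Repeated trisection of $\mathcal A_\rho$ produces annuli of width $3^jn$ for $0\le j\le d$. Call these *$j$-annuli*. For $t\le t_0$, let $N(\mathcal A,t)$ be the number of clusters of $\{X\ge t\}\cap\mathcal A$ that contain a crossing of $\mathcal A$ in $\{X\ge t_0\}$. This number is at most $CR^{d-1}$, and it cannot increase when $t$ decreases. Define
$$\nu_j=\max_{j\text{-annuli }\mathcal A}\mathbb E\big[(N(\mathcal A,t_j)-1)_+\big].$$

It suffices to show that $\nu_d\to0$. We will prove, for $0\le j<d$,
$$\nu_{j+1}\le\gamma(\nu_j+1),\qquad\gamma=CL^{6d^2}/R.\tag{16}$$
Since $\nu_0\le CR^{d-1}$ and $R=L^{7d^3}$, this gives $\nu_d\le CL^{6d^3}/R+d\gamma\to0$.

*Terminals.* Let $\mathcal A$ be a $(j+1)$-annulus with inner third $\mathcal A'$ and outer third $\mathcal A''$. Call the clusters counted by $N(\mathcal A',t_j)$ and $N(\mathcal A'',t_j)$ *terminals*. Their number $k$ satisfies $\mathbb Ek\le2\nu_j+2$.

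Let $\mathcal M$ be the union of the spheres in the middle third that lie at distance more than $6L$ from $\mathcal A'\cup\mathcal A''$. There are at least $n/2$ such spheres.

Condition on the noise within distance $L$ of $\mathcal A'\cup\mathcal A''$. This fixes the terminals, and $X$ remains an $L$-local field of the remaining noise. For $x\in\mathcal M$, the law of $X$ on $B_{4L}(x)$ is unaffected. So (8) holds for these $x$ at all levels $t\le t_0$, by (7) and (1).

For a configuration $\omega$, add all terminals to $\omega\cap\mathcal A$, and let $\mathcal N(\omega)$ be the number of resulting clusters that contain a terminal. The events $A^i=\{\mathcal N\le i\}$, $1\le i<k$, are increasing and nontrivial. Set
$$S(t)=\sum_{1\le i<k}\ \sum_{x\in\mathcal M}\mathbf 1\big[\{X\ge t\}\in(A^i)_x^+\setminus A^i\big].$$
Apply Lemma 6(a), and Lemma 5 with $w=1$, to each $A^i$ under the conditional law. Removing the conditioning gives
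$$\int_{t_{j+1}}^{t_j}\mathbb E[S(t)]\,dt\le2L^{4d^2+2}|B_{2L}|^2|B_{6L}|\;\mathbb Ek\le L^{6d^2}(2\nu_j+2).\tag{17}$$

*A lower bound on $S(t)$.* Let $t\in[t_{j+1},t_j]$, and suppose that $\mathcal E$ holds and $N(\mathcal A,t)\ge2$. The terminals lie in $\{X\ge t\}$. Call a cluster of $\{X\ge t\}\cap\mathcal A$ *marked* if it contains a terminal. Every cluster counted by $N(\mathcal A,t)$ is marked and meets every sphere of $\mathcal M$.

For each $x\in\mathcal M$, the box $B_L(x)$ meets a marked cluster. Indeed, the path supplied by $\mathcal E$ lies in $\{X\ge t_0\}$, and it crosses $\mathcal A'$ or $\mathcal A''$ before it first leaves $\mathcal A$. Colour $x$ by one such marked cluster, choosing the cluster of $x$ itself whenever that is marked.

Each sphere of $\mathcal M$ is connected and carries at least $N(\mathcal A,t)\ge2$ colours. So at least $N(\mathcal A,t)$ of its sites have a neighbour of another colour. For such a site $x$, the box $B_{2L}(x)$ contains sites $u,v$ of distinct marked clusters. Any path from $u$ to $v$ in $B_{4L}(x)\subset\mathcal A$ lowers $\mathcal N$. Hence $x$ contributes to $S(t)$, with $i=\mathcal N-1$.

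We have shown that, for all $t\in[t_{j+1},t_j]$,
$$S(t)\ge\tfrac n2\,\big(N(\mathcal A,t_{j+1})-1\big)_+\mathbf 1_{\mathcal E}.$$
The event $\mathcal E^c$ contributes at most $C/R$ to $\nu_{j+1}$. Together with (17), this proves (16). ∎

We also need a standard geometric fact.

**Lemma 11.** *Let $1\le s\le N/10$, and suppose that all $*$-components of $\mathbb B\subset B_N$ have diameter less than $s$. Then some $*$-connected set $\mathcal G\subset B_N\setminus\mathbb B$ meets every $*$-connected subset of $B_N$ of diameter at least $s$.*

*Proof.* Work in $B_N$ with $*$-adjacency. For a component $S$ of $\mathbb B$, the complement of its bounding box is connected. Let $O_S$ be the component of $B_N\setminus S$ containing that complement, and call $B_N\setminus O_S$ the *hull* of $S$. It is connected and has diameter less than $s$.

If one component of $\mathbb B$ lies in the hull of another, their hulls are nested. Otherwise their hulls are disjoint and non-adjacent. Let $\mathcal G$ be the complement of the union of the maximal hulls. A connected set that avoids $\mathcal G$ lies in a single hull, so its diameter is less than $s$.

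The cycle space of our graph is generated by triangles. By [Ti, Lemma 2], the sites of $O_S$ adjacent to $S$ therefore form a connected set. For a maximal hull, this set lies in $\mathcal G$. Any path between two sites of $\mathcal G$ can be rerouted along these sets, so $\mathcal G$ is connected. ∎

### Proof of Theorem 2

Take $h_2<h_1<\tilde h$. Let $G$ consist of the functions satisfying (G1), (G2) and $|\psi|\le M$ on $B_{8\rho}$. By Proposition 10, we can fix $\rho$ and then take any sufficiently large $M$ so that Lemma 4 applies.

Write $Q_v=\rho v+Q$. If $v,v'$ are good and $*$-adjacent, their paths from (G1) both cross $\rho v+\mathcal A_\rho$. By (G2), these paths are connected at level $h_2$.

Let $s=\lceil R^{1/4}\rceil$. Let $\mathcal D$ be the event that no bad $*$-path in $B_R$ has diameter at least $s$. By Lemma 4, $\mathbb P[\mathcal D^c]\le|B_R|e^{-s^{b_0}}$.

On $\mathcal D$, for $10s\le N\le R$, Lemma 11 gives a $*$-connected set $\mathcal G\subset B_N$ of good sites. Hence a single cluster $\mathcal C$ of $\{\phi\ge h_2\}\cap B_{\rho(N+6)}$ has the following two properties for every $v\in\mathcal G$:

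- it meets $Q_v$;
- it contains every crossing of $\rho v+\mathcal A_\rho$ in $\{\phi\ge h_1\}$.

Fix $b<\min(b_0,1)/4$.

**Parts 1 and 2.** With $N=\lfloor R/\rho\rfloor-6$, the cluster $\mathcal C$ lies in $B_R$. Its diameter is at least $R$, because $\mathcal G$ meets every segment of length $s$ in $B_N$.

With $N=\lceil R/\rho\rceil$, the cluster $\mathcal C$ lies in $B_{2R}$. Every cluster of $\{\phi\ge h_1\}\cap B_R$ of diameter at least $\sqrt R$ meets some $Q_v$ with $v\in\mathcal G$. It then crosses $\rho v+\mathcal A_\rho$, so it lies in $\mathcal C$.

This proves the conclusion of part 2 for all $h<h'<\tilde h$. Apply Borel–Cantelli along $R=2^k$, using existence at level $h'$ and uniqueness for the pair $(h,h')$. This produces an infinite cluster at level $h$, so $\tilde h\le h_*$. By (5) and Corollary 9,
$$\tilde h=h_*=h_{**}\in\mathbb R .$$
Parts 1 and 2 follow.

**Part 3.** Let $h<h_2<h_1<h_*$, take $M>\max(|h|,|h_1|)$, and use $N=\lfloor R/\rho\rfloor-6$. Partition $B_R$ into rectangular cells $\hat Q_v\supset Q_v$, $v\in B_N$, by extending the outermost boxes $Q_v$ up to the boundary of $B_R$. Then $\hat Q_v\subset B_{7\rho}(\rho v)$.

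Let $\mathcal H$ be the $\sigma$-field recording, for each site $x$, which of the intervals
$$(-\infty,-M),\quad[-M,h_2),\quad[h_2,h_1),\quad[h_1,M],\quad(M,\infty)$$
contains $\phi_x$. The event $\mathcal D$ and the sets $\mathcal G$ and $\mathcal C$ are $\mathcal H$-measurable.

Each of the three bounded intervals has a part of positive length above $h$. The cells have finitely many possible shapes. So finite energy gives $c>0$ such that, whenever $v$ is good,
$$\mathbb P\big[\phi\ge h\text{ on }\hat Q_v\ \big|\ \mathcal H,\ \phi|_{\hat Q_v^c}\big]\ge c.\tag{18}$$

Condition on $\mathcal H$, assume $\mathcal D$, and fix $x\in B_R$. Reveal $\phi$ on the cell of $x$. Then repeatedly reveal a new cell adjacent to the cluster of $x$ in the revealed part of $\{\phi\ge h\}$, until none remains. Each time a cell indexed by $\mathcal G$ is revealed, (18) shows that it is entirely open with conditional probability at least $c$. In that case $x$ is connected to $\mathcal C$ within $B_R$.

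If the cluster of $x$ has diameter at least $\sqrt R$, the indices of the cells it meets contain at least $cR^{1/4}$ disjoint $*$-connected sets of diameter at least $s$. So at least $cR^{1/4}$ cells indexed by $\mathcal G$ are revealed. The probability that the cluster of $x$ is this large and does not contain $\mathcal C$ is therefore at most $(1-c)^{cR^{1/4}}$.

A union bound over $x$ proves part 3. The same constants work at every level below $h$. ∎
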